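# The exact cost of on-line tape reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hennie and Stearns showed in 1966 that two tapes can simulate $t$ steps of any multitape Turing machine in time $O(t\log t)$. We improve this to $O(t\log t/\log\log t)$ and prove that the new bound is optimal for on-line simulation. For every $k$, simulating $k+1$ pushdown stores on-line with $k$ tapes takes time $\Omega(t\log t/\log\log t)$, even with randomization and head-to-head jumps. The previous lower bound, due to Paul, was $\Omega(t(\log t)^{1/(k+1)})$. We obtain a universal Turing machine with sublogarithmic overhead, a sharper general time hierarchy theorem, and the exact on-line interpretation overhead for the register machines used in implicit computational complexity.

## 1. Introduction

Marion [10] characterizes the classes $\mathrm{DTIME}(n^d)$ of register machines by strict ramified recursion, and studies how to jump out of them by diagonalization. As he points out, at this resolution the cost of simulating one machine by another matters. Each machine in such a class has its own number of registers or tapes, whereas a universal or diagonalizing machine has a fixed number. This leads to a classical question: *what does it cost to simulate many tapes by a few?*

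### Previous results

Hartmanis and Stearns [5] simulated $t$ steps of any multitape machine on one tape in time $O(t^2)$. This is optimal for one tape [8, 9]. Hennie and Stearns [6] achieved $O(t\log t)$ with two tapes. Their simulation is *on-line*: it reads inputs and writes outputs in the same order as the simulated machine. It is the source of the logarithmic factor in the standard universal machine and time hierarchy theorem. To my knowledge, it has not been improved for any fixed number of simulating tapes. Pippenger and Fischer [15] showed that $t\log t$ is optimal for on-line simulators whose head movements are oblivious.

For unrestricted head movements, Rabin [17] (for $k=1$) and Aanderaa [1] (for all $k$) proved that $k$ tapes cannot simulate $k+1$ tapes in real time. Building on the information-theoretic method of Paul, Seiferas and Simon [14], Paul [13] proved the on-line lower bound $\Omega(t(\log t)^{1/(k+1)})$. Paturi, Seiferas, Simon and Newman-Wolfe [12] treat probabilistic simulators and head-to-head jumps.

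### New results

We close the gap by improving both bounds. Logarithms are binary. Put
$$\lambda(x)=\frac{\log x}{\log\log x}\quad(x\ge16),\qquad \lambda(x)=2\quad(x<16).$$

**Theorem 1 (upper bound).** From every deterministic multitape Turing machine $M$ one can construct a deterministic machine, with one tape and one pushdown store, that simulates $M$ on-line. It simulates the first $t$ steps in time $O((t+n)\lambda(s))$ and space $O(s)$. Here $n$ is the length of the input initially on a work tape, if any, and $s=O(t+n)$ is the space used by $M$ in these steps, including that input.

In particular, for $t\ge n$, two tapes simulate any number of tapes in time $O(t\log t/\log\log t)$.

For the lower bound, let $\mathrm{STACKS}_m$ be the following on-line task. Commands $\mathrm{push}_i(0)$, $\mathrm{push}_i(1)$ and $\mathrm{pop}_i$, for $1\le i\le m$, act on $m$ initially empty stacks. Each command must be answered before the next is read. The answer is the popped bit, or $0$ if no bit is popped. A machine with $m$ pushdown stores does this in real time.

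**Theorem 2 (lower bound).** Let $S$ be a randomized on-line machine with $k\ge 1$ heads on one-dimensional tapes, with head-to-head jumps allowed. There is $c>0$ with the following property. For every sufficiently large $t$, there is a distribution on sequences of at most $t$ commands of $\mathrm{STACKS}_{k+1}$ such that
$$\Pr\big[S\text{ answers all commands correctly within }c\,t\lambda(t)\text{ steps}\big]=O(1/\lambda(t)).$$

**Corollary 3.** For all fixed $m>k\ge2$, the worst-case time needed to simulate $t$ steps of an $m$-tape machine on-line with $k$ tapes is
$$\Theta\!\left(\frac{t\log t}{\log\log t}\right).$$

Section 5 gives the consequences for universal machines, time hierarchies and Marion's classes.

Theorem 1 applies to ordinary off-line computation as well. Theorem 2 concerns on-line computation only, as do the earlier lower bounds for $k\ge2$. It does not give a lower bound for off-line language recognition.

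### Ideas

Suppose all heads of $M$ move at roughly constant velocities. Then their tapes can be interleaved in advance, in the proportions in which they will be read, and one head can serve them all. This lets a recursive simulation descend through about $\log\log t$ binary scales at the price of one. We predict the velocities from a short initial sample. An energy argument shows that, whatever $M$ does, the prediction fails at few scales on average.

For the lower bound, we misalign the stacks by small random amounts at $\Theta(\lambda(t))$ widely separated scales. There are $k+1$ offsets but only $k$ heads, so no layout prepared in advance can serve more than a small fraction of the offsets. The simulator must therefore do a linear amount of fresh work at most scales.

The recursion on tape windows follows [6, 15]. The energy argument is the orthogonality of martingale increments, which Drucker [3] and Qiao and Valiant [16] used to predict averages of arbitrary sequences. Charging revisits of cells to a tree of time intervals is the overlap, or information-transfer, method [1, 2, 11]. The new ingredients are the speculative interleaving, the hard distribution, and the count of head positions against offsets.

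## 2. Conventions

Work tapes are one-dimensional and two-way infinite, over a finite alphabet. Except in Theorem 2, each has one head. A machine may also have one-way input and output terminals, which do not count as tapes. A simulation is on-line if it performs the same sequence of read and write events at these terminals. An off-line input is placed on a work tape, with the head on its first cell.

In Theorem 2, several heads may share a tape and detect when they coincide. In one step, each head reads and writes its cell, and then either moves by at most one cell or jumps to the cell of another head. The machine may use a fresh random bit in each step. Reads and answers alternate, and a command is read at a later step than the preceding answer.

Implied constants may depend on the machines, but not on inputs or running times.

## 3. The simulation

Let $M$ have $m$ tapes. If $M$ halts, we let it idle. The simulator $S$ has a pushdown store and one tape with a constant number of tracks.

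### 3.1 Linear-time operations

Inside a delimited zone of its tape, $S$ can perform the following operations in time linear in the length of the zone. Both leave the pushdown as they found it.

* **Transfer.** Two sets of cells are marked on specified tracks, each ordered from left to right or from right to left. Copy the symbols of the first set, in order, into the second, until one set is exhausted. To do so, push a separator, push the source in reverse order, pop it into the destination, and discard what remains.
* **Repeat.** Fill a marked segment with consecutive copies of a given word. Each copy is transferred from the preceding one, at a cost proportional to its length.

All numbers are stored in unary, as lengths of marked segments, with a sign if needed. Transfers let us add, subtract and compare them. To divide by $B$, repeat a word of length $B$ that contains one mark, and collect the marks by a transfer. All these operations take linear time.

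### 3.2 Frames

Fix powers of two $B$ and $T$ with $2\le B\le T$. We first show how to simulate $T$ steps.

For a power of two $L\ge B$, an **$L$-frame** is a segment of $6L+1$ cells of the tape of $S$. For each $i\le m$, one track holds a window $[c_i-3L,c_i+3L]$ of tape $i$ of $M$. The head mark is treated as part of the scanned symbol. Further tracks hold the state of $M$, the numbers $L$ and $B$, a return address, and notes belonging to the calling procedure. The absolute coordinates $c_i$ are not stored.

The frame is **ready** if its contents are current and each head of $M$ is within distance $L$ of the centre of its window. The next $L$ steps then take place inside the windows.

We construct a recursive procedure with the following specification.

> $\mathrm{Sim}(L)$ starts at a ready $L$-frame that has only blanks to its right. It performs the next $L$ steps of $M$, including their input and output, and updates the frame, keeping the same windows. On return, the rest of the tape, the caller's notes and the pushdown are unchanged.

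If $L<B^2$, the call is a *leaf*. It simulates each step by sweeping the frame, in total time $O(L^2)=O(B^2L)$.

Otherwise put $b=L/B\ge B$. Divide the $L$ steps into rounds $0,\dots,B-1$ of $b$ steps each. Let $p(\sigma)\in\mathbb Z^m$ be the vector of head positions after $\sigma$ steps of this call.

An **ordinary round** builds a $b$-frame, centred at the current heads, just to the right of the $L$-frame. It calls $\mathrm{Sim}(b)$, copies the result back, and erases the small frame. Apart from the recursive call, this costs $O(L)$. We want most rounds to cost only $O(b)$.

### 3.3 The procedure at a non-leaf call

**Step 1: sample.** Mark the initial head positions and run round $0$ as an ordinary round. Compute
$$\delta=p(b)-p(0),\qquad\text{so that } \|\delta\|_\infty\le b.$$
We predict that round $j$ will start near $p(0)+j\delta$. For $1\le j\le B-1$, define the predicted windows
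$$W_{j,i}=[\,p_i(0)+j\delta_i-3b,\ p_i(0)+j\delta_i+3b\,].$$
The *direction* of tape $i$ is the sign of $\delta_i$, chosen arbitrarily if $\delta_i=0$.

**Step 2: interleave.** A *packet* is a block of $b$ cells with $m$ tracks. For $2\le j\le B-1$, track $i$ of the packet $P_j$ holds the $|\delta_i|$ current symbols of $W_{j,i}\setminus W_{j-1,i}$, with padding. To the right of the $L$-frame, write
$$P_{B-1}\ P_{B-2}\ \cdots\ P_2\ F.$$
Here $F$ is a $b$-frame with windows $W_{1,i}$, carrying $\delta$ among the caller's notes. Since $p(b)=p(0)+\delta$, the frame $F$ is ready.

This step takes time $O(L)$. For fixed $i$, the sets $W_{j,i}\setminus W_{j-1,i}$ are consecutive segments in the direction of tape $i$. Repeat a mask of length $b$ with $|\delta_i|$ marks across the packet area. A single transfer from the $L$-frame then fills track $i$ of all the packets.

**Step 3: fast rounds.** For $j=1,2,\dots$, do the following.

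1. Call $\mathrm{Sim}(b)$ on $F$. This performs round $j$.
2. If no packet remains, that is, if $j=B-1$, go to Step 4. Also go to Step 4 if
$$\|p((j+1)b)-p(0)-(j+1)\delta\|_\infty>b. \tag{1}$$
3. Otherwise *slide* the frame. Push the symbols of $W_{j,i}\setminus W_{j+1,i}$, for all $i$, onto the pushdown as one packet $E_j$. Shift the tracks of $F$ to the windows $W_{j+1,i}$, taking the missing symbols from the adjacent packet $P_{j+1}$. Move $F$ left by $b$ cells, over the used packet, and blank the vacated cells.

Test (1) compares $\delta$ with the offsets of the heads from the centre of $F$. Hence the test and the slide involve only $F$ and the adjacent packet. Each fast round costs $O(b)$, apart from its recursive call.

**Step 4: write back.** Suppose the last fast round was round $j$. Pop the packets $E_{j-1},\dots,E_1$ onto the tape. For each $i$, the symbols on track $i$ of $E_1,\dots,E_{j-1},F$ cover the interval $W_{1,i}\cup\dots\cup W_{j,i}$ consecutively, in the direction of tape $i$. Copy them into the $L$-frame by a constant number of transfers, and copy the state. Erase everything to the right of the $L$-frame. This takes time $O(L)$.

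**Step 5: finish.** Run any remaining rounds as ordinary rounds. There is one for each packet left unused in Step 3.

**Lemma 4.** The procedure meets its specification.

*Proof.* Use induction on $L$; leaves are immediate. Every small window has radius $3b$, and its centre is within $L-b$ of the initial head position. That position is within $L$ of the centre of the large window. Since $L+(L-b)+3b\le3L$, every small window lies inside the corresponding large one. Ordinary rounds are therefore correct by induction.

For fixed $i$, the windows $W_{1,i},W_{2,i},\dots$ are translates moving in one direction. So the indices $j$ for which a given cell lies in $W_{j,i}$ are consecutive. A cell entering $F$ has thus not been touched in an earlier fast round, and its copy in the packet is current. A cell leaving $F$ is not touched in a later fast round, so its copy on the pushdown stays current until Step 4.

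We slide only when (1) fails, so $F$ is ready at every recursive call. The tape to the right of $F$ is blank at that time. By induction, the call is correct and preserves the unused packets and the pushdown. Step 4 restores every cell that can have changed during the fast rounds, and Step 5 completes the $L$ steps. ∎

### 3.4 The prediction rarely fails

Call a non-leaf call **bent** if it leaves Step 3 because of (1). Excluding recursive calls, a non-leaf call of length $L$ costs $O(L)$ if it is not bent, and $O(BL)$ if it is bent.

Every non-leaf call makes exactly $B$ recursive calls, one per round. The calls made during $\mathrm{Sim}(T)$ therefore form a complete $B$-ary tree of depth at most $\log T/\log B$. On each level, their lengths sum to $T$.

**Lemma 5.** The lengths of all bent calls, over all levels, sum to at most $2mB^3T$.

*Proof.* For a call $I$ of length $L$, define its velocity and energy by
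$$v(I)=\frac{p(L)-p(0)}{L}\in[-1,1]^m,\qquad \mathcal E(I)=L\,\|v(I)\|_2^2.$$
Suppose $I$ has children $I_0,\dots,I_{B-1}$, with velocities $v_0,\dots,v_{B-1}$. Their mean is $v(I)$, so
$$G(I):=\sum_{l}\mathcal E(I_l)-\mathcal E(I)=b\sum_{l}\|v_l-v(I)\|_2^2\ \ge\ 0.$$
The sum of $G(I)$ over all non-leaf calls telescopes. It is at most the total energy of the leaves, so
$$\sum_I G(I)\le mT. \tag{2}$$

Now suppose $I$ is bent. Since $\delta=bv_0$, inequality (1) says that
$$\Big\|\sum_{l=1}^{j}(v_l-v_0)\Big\|_\infty>1$$
for some $j<B$. Hence $\|v_l-v_0\|_2>1/B$ for some $l\ge1$. It follows that
$$G(I)\ge b\big(\|v_l-v(I)\|_2^2+\|v_0-v(I)\|_2^2\big)\ge\frac b2\|v_l-v_0\|_2^2>\frac{L}{2B^3}.$$
Combining this with (2) proves the lemma. ∎

The non-leaf calls that are not bent cost $O(T\log T/\log B)$ in total. The bent calls cost $O(B^4T)$ by Lemma 5. The leaves cost $O(B^2T)$. So $\mathrm{Sim}(T)$ takes time
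$$O\!\left(T\Big(\frac{\log T}{\log B}+B^4\Big)\right). \tag{3}$$
For $T\ge16$, choose
$$B=2^{\max\{1,\ \lfloor(\log\log T)/5\rfloor\}}.$$
Then $\log B=\Theta(\log\log T)$ and $B^4=O((\log T)^{4/5})$, so (3) is $O(T\lambda(T))$.

Each active call of length $L$ occupies $O(L)$ cells of the tape and the pushdown. The lengths of the active calls decrease geometrically, so the space used is $O(T)$.

### 3.5 Proof of Theorem 1

Flag every cell of $M$ that holds input initially or has been visited. On each tape, the flagged cells form an interval containing the head.

The simulation runs in phases. At the start of a phase, let $T$ be the least power of two that is at least $16$ and at least the number of flagged cells. Compute $T$ and $B$ by repeated doubling and halving. Build a $T$-frame centred at the heads; it contains all flagged cells. These preparations take time $O(T)$. Then call $\mathrm{Sim}(T)$. If $M$ has halted at the end of the phase, extract its result and halt.

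Consider the phases that meet the first $t$ steps of $M$. Each has length $T=O(s)$. All but the last have total length at most $t$, and the last has length $O(s)=O(t+n)$. The total time is therefore $O((t+n)\lambda(s))$, and the space is $O(s)$. ∎

## 4. The lower bound

Let $S$ have $k$ heads and tape alphabet $\Gamma$, with $|\Gamma|\ge 2$. Put
$$m=k+1,\qquad g=\lceil\log|\Gamma|\rceil,\qquad \varepsilon=\frac1{16kg}.$$
Fix the sequence of random bits of $S$, so that its transitions are deterministic and may depend on the step number. Neither the input distribution nor the estimates below depend on this sequence. The randomized statement will follow by averaging.

We use one property of tapes.

> **Locality.** The cells scanned during $\sigma$ consecutive steps form a union of at most $k$ intervals. Each such cell is within distance $\sigma$ of a head position at the start of those steps.

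This remains true with jumps, because every connected component of the scanned set contains an initial head position.

### 4.1 The hard distribution

For large $t$, define
$$H=\Big\lfloor\frac{\lambda(t)}{4m+2}\Big\rfloor,\qquad B=H^{2m+1},\qquad R=B/H.$$
Since $H\le\log t$, we have $B^H\le\sqrt t$. Put
$$\ell_0=4\Big\lfloor\frac{t}{16mB^H}\Big\rfloor,\qquad \ell_h=\ell_0B^h,\qquad N=\ell_H.$$
For large $t$,
$$\frac t{8m}\le N\le\frac t{4m},\qquad \ell_0\ge\frac{\sqrt t}{8m}. \tag{4}$$

The command sequence first pushes $2N$ independent uniform bits onto each stack. Call these data $X$.

The remaining commands are pops, organized by a complete $B$-ary tree of height $H$. Each internal node $u$ receives an independent uniform **label**
$$r(u)\in\{0,\dots,R-1\}^m.$$
The commands of a node are defined recursively.

* A leaf pops each stack $\ell_0$ times, in a fixed order.
* A node $u$ of height $h\ge1$ first pops stack $i$ exactly $r_i(u)\,\ell_{h-1}$ times, for $i=1,\dots,m$. It then executes the commands of its $B$ children in order.

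After the pushes, we execute the commands of the root.

Since $R\ell_{h-1}=\ell_h/H$, induction shows that a node of height $h$ pops each stack between $\ell_h$ and $(1+h/H)\ell_h$ times. So no stack underflows, and there are at most $4mN\le t$ commands.

Stop $S$ after $\tau=\lfloor\varepsilon HN\rfloor$ steps. By (4), $\tau=\Theta(t\lambda(t))$. Call the run **successful** if all commands have been answered correctly by then. We show that this has probability $O(1/H)$.

### 4.2 Overlap and cheap nodes

The *steps of a node* begin just after the answer to the command preceding it. They end with the answer to its last command. The *weight* of a node $w$ of height $h$ is $\ell(w)=\ell_h$. The nodes of each height have total weight $N$.

Let $w$ have parent $u$. Its **overlap** $\mathcal O(w)$ is the set of cells that are scanned during $w$ and were also scanned during $u$ before $w$ began.

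**Lemma 6.** In a successful run, $\sum_{w}|\mathcal O(w)|\le k\tau$, where $w$ ranges over all non-root nodes.

*Proof.* Charge a cell $x\in\mathcal O(w)$ to the pair $(\sigma,x)$, where $\sigma$ is the first step of $w$ that scans $x$. Let $\sigma'$ be the last step before $\sigma$ that scans $x$. Then $\sigma'$ belongs to the parent of $w$, but not to $w$. So $w$ is the highest node containing $\sigma$ and not $\sigma'$, and the pair $(\sigma,x)$ determines $w$. There are at most $k$ such pairs for each step. ∎

A node $w$ is **quick** if it is completed within the first $\tau$ steps and has at most $H\ell(w)$ steps. A non-root node $w$ is **cheap** if

* both $w$ and its parent are quick,
* all answers during $w$ are correct, and
* $|\mathcal O(w)|\le\ell(w)/(8g)$.

**Lemma 7.** In a successful run, the cheap nodes have total weight at least $HN/4$.

*Proof.* The non-root nodes have total weight $HN$. Nodes of equal height occupy disjoint time intervals. So on each level, the nodes that are not quick have total weight at most $\tau/H\le\varepsilon N$.

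The weight of an internal node equals the total weight of its children. Hence the first condition excludes weight at most $2\varepsilon HN\le HN/4$. The second excludes nothing. By Lemma 6, the third excludes weight at most $8gk\tau\le HN/2$. ∎

It remains to show that any given node is unlikely to be cheap.

### 4.3 Decoding the answers of a cheap node

Fix a height $h<H$, and write $\ell=\ell_h$ and $a=\ell/2$. Number the bits of each loaded stack from the top, starting at $0$. The **$h$-block** $(i,j)$ consists of bits $ja,\dots,(j+1)a-1$ of stack $i$. Distinct $h$-blocks are disjoint.

For a node $w$ of height $h$, let $n_i(w)$ be the number of pops of stack $i$ before $w$. Define
$$j_i(w)=\lceil n_i(w)/a\rceil,\qquad j(w)=(j_1(w),\dots,j_m(w)).$$
Since $w$ pops each stack at least $2a$ times, it pops the whole block $(i,j_i(w))$ for every $i$.

Cut each tape of $S$ into consecutive **chunks** of $H\ell$ cells. For each head, take the chunk containing it at the start of $w$, together with the two neighbouring chunks. The **view**
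$$z(w)\in\Gamma^{3kH\ell}$$
lists the contents that these chunks had *at the start of the parent of $w$*.

**Lemma 8.** For large $t$, there is a partial function $D_h$ on $\Gamma^{3kH\ell}\times\{0,1\}^{a/2}$, not depending on $X$ or on the labels, with the following properties. Each value of $D_h$ consists of the name of an $h$-block and a string of $a$ bits. Whenever a node $w$ of height $h$ is cheap and $1\le i\le m$, there is a string $y$ such that $D_h(z(w),y)$ is the name $(i,j_i(w))$ together with the true content of that block.

*Proof.* Let $y$ encode the following, in a fixed self-delimiting format:

1. the numbers $i$ and $n_i(w)$, and the state, head positions and step number of $S$ at the start of $w$;
2. the labels in the subtree of $w$;
3. the set $\mathcal O(w)$;
4. the contents of $\mathcal O(w)$ at the start of $w$.

Item 1 takes $O(\log t)$ bits. The subtree has fewer than $\ell/\ell_0$ internal nodes, so item 2 takes $O((\ell/\ell_0)\log t)$ bits. By locality, $\mathcal O(w)$ is the intersection of two unions of at most $k$ intervals. It is thus a union of at most $k^2$ intervals, and item 3 takes $O(\log t)$ bits. Item 4 takes at most $\ell/8$ bits.

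By (4), the total is at most $\ell/8+O(\ell\log t/\sqrt t)$. For large $t$ this is at most $\ell/4=a/2$. Pad $y$ to that length.

Consider a cell scanned during $w$. If it belongs to $\mathcal O(w)$, then $y$ gives its content at the start of $w$. Otherwise, it was not scanned between the start of the parent and the start of $w$, so its content did not change in that period. Since $w$ is quick, the cell lies within distance $H\ell$ of a head position at the start of $w$. Its content therefore appears in $z(w)$, at a place determined by item 1.

Item 2 determines the commands of $w$. So from $z(w)$ and $y$ one can replay $S$ throughout $w$. Its answers are correct, and $n_i(w)$ identifies those that form the block $(i,j_i(w))$. Let $D_h$ be this decoding procedure, undefined whenever it fails. ∎

For a word $z\in\Gamma^{3kH\ell}$, let $A_h(z)$ be the set of $h$-blocks that $D_h(z,y)$ outputs, with their true content, for at least one $y$. This set depends on $X$ but not on the labels. Put
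$$q=12kgH+2.$$
Call $X$ **typical** if $|A_h(z)|<q$ for every $h<H$ and every word $z$.

**Lemma 9.** $X$ is typical with probability at least $1-H2^{-\ell_0/2}$.

*Proof.* Fix $h$. There are at most $2^{6kgHa+qa/2}$ tuples $(z,y_1,\dots,y_q)$. If the values $D_h(z,y_1),\dots,D_h(z,y_q)$ name $q$ distinct blocks, they prescribe $qa$ distinct bits of $X$. They are all correct with probability $2^{-qa}$. Therefore
$$\Pr\big[\exists z:\ |A_h(z)|\ge q\big]\le2^{6kgHa-qa/2}=2^{-a}\le 2^{-\ell_0/2}.$$
Sum over the $H$ heights. ∎

Typicality covers every word $z$. It therefore applies to the tape contents of $S$, however $S$ encodes its data.

### 4.4 Counting head positions against offsets

**Lemma 10.** Fix a typical $X$. Every non-root node is cheap with probability $O(1/H)$ over the labels.

*Proof.* Let $w$ have height $h$ and parent $u$, and write $\ell=\ell_h$. Condition on all labels except $r(u)$. This fixes all commands before $u$. Because $S$ is on-line, it also fixes the configuration of $S$ at the start of $u$. If $S$ does not reach $u$ in time, then $w$ is not cheap, so assume it does.

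Suppose $w$ is cheap. Then $u$ has at most $HB\ell$ steps. By locality, each head at the start of $w$ is within distance $HB\ell$ of one of the $k$ head positions at the start of $u$. So it lies in one of at most $k(2B+1)\le3kB$ fixed chunks. The view is read from the fixed configuration at the start of $u$. Hence $z(w)$ belongs to a set $Z$ of at most $(3kB)^k$ words, and $Z$ does not depend on $r(u)$.

By Lemma 8, all $m$ blocks $(i,j_i(w))$ belong to $A_h(z(w))$. Thus $j(w)$ belongs to
$$J=\bigcup_{z\in Z}\big\{(j_1,\dots,j_m):\ (i,j_i)\in A_h(z)\text{ for all }i\big\}.$$
The set $J$ does not depend on $r(u)$. Since $X$ is typical, $|J|\le(3kB)^kq^m$.

On the other hand, $n_i(w)$ equals $r_i(u)\ell$ plus a number fixed by the conditioning. Since $\ell=2a$, we have $j(w)=j^*+2r(u)$ for a fixed vector $j^*$. So $j(w)$ is uniformly distributed over $R^m$ distinct vectors. Using $m=k+1$,
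$$\Pr[w\text{ is cheap}]\le\frac{(3kB)^kq^m}{(B/H)^m}=\frac{(3k)^k(qH)^m}{B}=O\!\left(\frac{H^{2m}}{H^{2m+1}}\right)=O(1/H).\qquad∎$$

### 4.5 Proof of Theorem 2

Fix a typical $X$. The non-root nodes have total weight $HN$. By Lemma 10, the expected weight of the cheap nodes is $O(N)$. By Lemma 7, success requires this weight to be at least $HN/4$. Markov's inequality bounds the probability of success by $O(1/H)$.

By Lemma 9, atypical data add at most $H2^{-\ell_0/2}=O(1/H)$ to this probability. The bounds hold uniformly for every sequence of random bits of $S$, so they hold after averaging. Since $H=\Theta(\lambda(t))$ and $\tau=\Theta(t\lambda(t))$, the theorem follows. ∎

Corollary 3 follows from Theorems 1 and 2, because a tape can serve as a pushdown store.

## 5. Consequences

### 5.1 Universal machines and the time hierarchy

**Corollary 11.** There is a fixed machine $U$, with one tape and one pushdown store, with the following property. Every deterministic multitape machine $M$ with binary input and output has a code $e$ such that, given $e$ and an input $x$, $U$ simulates $t\ge|x|$ steps of $M$ on $x$ in time $O_M(t\lambda(t))$. The simulation is on-line. No on-line universal machine with a fixed number of tapes achieves time $o(t\lambda(t))$ for every $M$.

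*Proof.* Let $e$ be the transition table of the simulator given by Theorem 1, with its symbols encoded as binary blocks. The machine $U$ converts $x$ to this encoding in time $O_M(|x|+1)$, using its pushdown. It keeps the table and the current state on a separate track next to its head, and moves them along with the head. Each step of the simulator then costs $O_M(1)$.

For optimality, suppose a universal machine has $k$ tapes. Fix its program for $\mathrm{STACKS}_{k+1}$ and apply Theorem 2. ∎

Here $\mathrm{DTIME}(t)$ denotes the languages decided by multitape machines in time $O(t)$.

**Corollary 12.** Let $t_2$ be time-constructible and $t_1(n)\ge n$. If
$$\frac{t_1(n)\log t_1(n)}{\log\log t_1(n)}=o(t_2(n)),$$
then $\mathrm{DTIME}(t_1)\subsetneq\mathrm{DTIME}(t_2)$.

*Proof.* On input $x=1^j0e$, run $U$ on $(e,x)$ for $t_2(|x|)$ steps. Accept exactly when $U$ rejects within that time. This defines a language in $\mathrm{DTIME}(t_2)$. If a machine with code $e$ decided it in time $O(t_1)$, then for large $j$ the simulation would finish, giving a contradiction. ∎

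The classical hypothesis is $t_1\log t_1=o(t_2)$ [6]. Corollary 12 improves it for arbitrary constructible bounds. Finer separations were already known in special cases: by padding for smooth bounds such as $n^d$ [18], and when the number of tapes is fixed [4]. Neither method gives a faster simulation of all multitape machines.

### 5.2 Register machines and ramified recursion

Marion's register machines have finitely many registers holding binary words. In one step they can add, remove or test the first letter of a register, or assign one register to another. Assignment has unit cost, so its simulation on tapes needs an argument. The following lemma is an elementary amortized relative of Kosaraju's simulation of concatenable queues [7].

**Lemma 13.** For every register machine, there is a multitape Turing machine that simulates its first $t$ steps, one after another, in time $O(t+n)$ on inputs of total length $n$.

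*Proof.* Represent the $r$ registers by a rooted tree with letters on its edges and one pebble for each register. A register's word is read from its pebble up to the root. Every leaf carries a pebble. Cutting at the root, the pebbled vertices and the branching vertices splits the tree into at most $2r$ paths. Store each path as a double-ended queue, and record in the finite control how the paths and pebbles fit together.

A double-ended queue has constant amortized cost on tapes. Store it as two stacks, and split its contents evenly when a removal finds the required stack empty.

A test inspects one end of a path. Adding a letter creates a one-edge path and moves the pebble down. Removing a letter makes the edge above the pebble a separate path and moves the pebble up. An assignment only moves a pebble.

After each instruction, delete the paths that lead to no pebble. Then concatenate paths that meet at a vertex where we no longer cut, moving the letters of the shorter path into the longer.

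For path lengths $a_i$, use the potential
$$\Phi=\sum_i a_i+\sum_{i<j}\min(a_i,a_j).$$
Initially $\Phi=O(n)$. Each instruction raises $\Phi$ by $O(r)$ before the deletions and concatenations. A deletion lowers $\Phi$ by at least the length deleted. Concatenating paths of lengths $a$ and $a'$ lowers $\Phi$ by at least $\min(a,a')$, because $\min(a+a',c)\le\min(a,c)+\min(a',c)$. The total cost is therefore $O(t+n)$. ∎

Marion [10] proves that the functions in his class $\mathcal I_d(\mathbb W)$, defined by strict ramified recursion with tiers $0,\dots,d$, are those computable by register machines in time $O(n^d)$. His jump operator leads from this class to $\mathcal I_{d+1}(\mathbb W)$, at the price of a factor $n$. A universal function for the class costs much less.

**Corollary 14.**

1. There is a single machine with three registers such that, for every $d\ge1$ and every unary $f\in\mathcal I_d(\mathbb W)$, some code $e$ makes it compute $f(x)$ from $(e,x)$ in time $O_e(n^d\log n/\log\log n)$, where $n=|x|$.
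2. Equip register machines with one-way read and write instructions. Then the optimal overhead of an on-line universal register machine is $\Theta(\log t/\log\log t)$.

*Proof.* Apply Lemma 13 and then Corollary 11. The tape and pushdown of $U$ amount to three stacks. Three registers implement them with constant overhead, and input and output are converted in linear time. This proves the first statement and the upper bound in the second.

For the lower bound, Lemma 13 turns any proposed universal register machine into a $k$-tape machine with constant overhead, where $k$ does not depend on the interpreted program. Some register machine solves $\mathrm{STACKS}_{k+1}$ in constant time per command. By Theorem 2, interpreting it on-line for $t$ steps takes time $\Omega(t\lambda(t))$. ∎
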